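\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\Car}{\mathsf{c}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SP}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title{Singularities of conjugacy classes in bad characteristic}
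\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $C$ be a conjugacy class in a connected reductive group $G$ over
  an algebraically closed field $k$ of characteristic $p>0$, and let
  $X$ be the normalization of its closure. We show, for every $p$,
  that $X$ is Frobenius split and that $k[X]$ has a good filtration.
  When the derived group of $G$ is simply connected, $X$ has trivial
  canonical class and canonical singularities: the invariant volume
  form of $C$ is regular on every smooth model of $X$. In
  characteristic $0$ this regularity underlies the theorems of
  Deligne--Ranga Rao and of Hinich--Panyushev. The conclusion of the
  latter theorem does not survive at bad primes: we find a unipotent
  class of $\SP_{10}$ in characteristic $2$ for which $X$ is not
  Cohen--Macaulay. Our proof obtains the volume form from a congruence
  satisfied by the Steinberg character, by way of the theory of
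  weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$, a
connected reductive group $G$ over $k$, and a conjugacy class
$C\subset G$. The closure $\Cb$ need not be normal, and we study its
normalization $X=\Spec k[C]$. No hypothesis is made on $p$.

In characteristic $0$, an $\mathfrak{sl}_2$-triple provides a
resolution $G\times^P\mathfrak{g}_{\ge2}$ of the closure of a
nilpotent orbit, and the invariant volume form of the orbit extends to
a regular form on this resolution. Two basic theorems rest on this
fact. Deligne and Ranga Rao \cite{Rao} deduced that orbital integrals
converge. Hinich \cite{Hin} and Panyushev \cite{Pan} deduced that the
normalized orbit closure is Gorenstein with rational singularities.
McNinch \cite{McN} showed that in good characteristic the triple can
be replaced by an associated cocharacter defined over the ground
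field, and so carried Ranga Rao's argument over to that setting.

At a bad prime these tools are lost. Classes may be inseparable, and
the usual symplectic form is not available. There is no Springer
isomorphism between the unipotent and nilpotent varieties. Moreover,
there may be unipotent classes with no counterpart in characteristic
$0$, and we know of no general construction of a resolution of $\Cb$.
Recent work on orbital integrals in small characteristic avoids these
difficulties by replacing classes with Hesselink strata \cite{Lem}, or
by using the structure of a particular classical group \cite{KP}.

The geometry of $X$ in positive characteristic has mostly been studied
one family at a time. For $\GL_n$, Donkin \cite{Don} proved that $\Cb$
is normal and that $k[\Cb]$ has a good filtration, while Mehta and van
der Kallen \cite{MvdK} constructed Frobenius splittings and proved
that the singularities are rational; see also \cite{Tan,JPS}. Kumar,
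Lauritzen and Thomsen \cite{KLT} split the varieties $G\times^PU_P$,
and hence certain covers of Richardson classes. Thomsen \cite{Tho06}
treated the regular classes. Further families, in good characteristic,
are considered in \cite{Tho00,XS,BP}. We are not aware of an earlier
result of this kind which covers all classes at a bad prime.

Our main result, Theorem \ref{thm:main} with Corollary
\ref{cor:reductive}, is that for every $G$, every $C$ and every $p$:
(1) the variety $X$ is Frobenius split; (2) the $G$-module $k[C]$ has
a good filtration; and (3) if the derived group of $G$ is simply
connected, then $C$ has an invariant volume form which is regular on
every smooth variety mapping birationally to $X$. Assertion (3) says
that $X$ has trivial canonical class and canonical singularities. It
holds over any ground field (Corollary \ref{cor:ground}). For simply
connected $G$, all three assertions hold as well for the equivariant
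\'etale covers of $C$.

In characteristic $0$, assertion (3) is equivalent to the theorem of
Hinich and Panyushev. In \S\ref{sec:example} we show that at bad
primes it cannot be strengthened in either of the expected ways. The
variety $X$ is not strongly $F$-regular when $p$ divides the order of
the component group of the centralizer. More surprisingly, for $p=2$
there are unipotent classes of symplectic groups for which $X$ is not
Cohen--Macaulay (Theorem \ref{thm:example}).

The splitting is given by the $(p-1)$-st power of the function
$\Delta$ whose non-vanishing locus is the big cell $\Omega$. This
function, a matrix coefficient of the Steinberg module, is the one
used in \cite{KLT}. There it is shown to be a splitting by a
computation in coordinates, but for a general class we have no
coordinates and no volume form to begin with. We therefore proceed in
the opposite order. In \S\ref{sec:module} we show that if a form
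$\eta$ of top degree on $C\cap\Omega$ is fixed by the Cartier
operator, then $\Delta\eta$ is $G$-invariant. It remains to find one
such $\eta\ne0$. In \S\ref{sec:character} we prove a congruence for
the sum of a class function over the rational points of $\Omega$. In
\S\ref{sec:weights} we apply it to the intersection complex of $\Cb$
and find a cohomology class of weight $0$. Such a class has a
combinatorial description on an alteration, which lets us move it from
$\ell$-adic to $p$-adic \'etale cohomology; there it yields $\eta$.

The idea of detecting a splitting by counting points appears in work
of Knutson \cite{Knu}, and the relation between such congruences and
cohomology of slope less than $1$ is studied in \cite{BBE}. Our
results say nothing about the normality of $\Cb$ itself, nor about
nilpotent orbits in the Lie algebra at bad primes.

\section{Generalities concerning conjugacy classes}
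\label{sec:general}

Varieties are reduced and irreducible. Except in
\S\ref{sub:reductive}, the group $G$ is semisimple and simply
connected.

\subsection{The big cell}
Choose opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Put $r=\dim T$
and $N=\dim U$. Let $W$ be the Weyl group, write $|w|$ for the length
of $w\in W$, and let $\rho$ be half the sum of the roots of $B$. There
is a function $\Delta\in k[G]$ with
\[
  \Delta(vtu)=\rho(t)\qquad(v\in U^-,\ t\in T,\ u\in U),
\]
and its non-vanishing locus is $\Omega=B^-B$. If $Y$ is a variety with
a given morphism to $G$, we write $Y_\Delta$ for the inverse image of
$\Omega$, and we regard $\Delta$ as a function on $Y$. Every element
of $G$ has a conjugate in $B\subset\Omega$.

\subsection{Closures of classes}
Let $C$ be the class of an element $g$ with Jordan decomposition
$g=su$, where $s\in T$, and put $d=\dim C$. The centralizer $M$ of $s$
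is connected and reductive \cite[2.11]{Hum}. We may suppose that
$u\in U\cap M$. Consider the proper morphism
\[
  \pi:G\times^BsU\to G,\qquad [x,b]\mapsto xbx^{-1}.
\]
Its source is smooth of dimension $2N$.

\begin{lem}
  \label{lem:closure}
  \begin{enumerate}
  \item The image of $\pi$ is the union of the finitely many classes
    of elements $su'$ with $u'\in M$ unipotent. It contains $\Cb$, and
    $s\in\Cb$.
  \item The reduced fibre $\pi^{-1}(su')$ is the variety of Borel
    subgroups of $M$ containing $u'$. If it has dimension $e$, the
    class of $su'$ has dimension $2N-2e$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The semisimple part of an element of $sU$ is conjugate to $s$ under
  $U$, and every unipotent element of $M$ is $M$-conjugate to one in
  $U\cap M$. This describes the image, which is closed. The finiteness
  is Lusztig's theorem \cite{Lus}. Conjugating $su$ by a regular
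  dominant cocharacter shows that $s\in\Cb$.

  If $x^{-1}su'x\in sU$, we may change $x$ within $xB$ so that
  $x\in M$. The condition then reads $x^{-1}u'x\in U\cap M$, which
  gives the fibre. In every characteristic the centralizer of $u'$ in
  $M$ has dimension $r+2e$; see \cite[II.10.15]{Spa} or
  \cite[Ch.~6]{Hum}.
\end{proof}

In particular, $\Cb\smallsetminus C$ has codimension at least $2$ in
$\Cb$.

Let $Z$ be the scheme-theoretic centralizer of $g$, so that $C=G/Z$.
By a \emph{cover} of $C$ we mean a variety $O=G/Z'$, where $Z'$ is an
open subgroup scheme of $Z$. Then $O\to C$ is finite and \'etale. By
the statement about codimension, $X=\Spec k[O]$ is the normalization
of $\Cb$ in the function field of $O$, and $O$ is open in $X$ with
complement of codimension at least $2$.

\begin{lem}
  \label{lem:one-point}
  The variety $X$ has exactly one point above $s$.
\end{lem}

\begin{proof}
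  The class of $s$ is closed, so its inverse image in $X$ is a finite
  union of closed orbits. Invariants separate closed orbits, and
  $k[X]^G=k$; hence there is just one such orbit. Thus the connected
  group $M$ is transitive on the finite fibre over $s$.
\end{proof}

\subsection{Differential forms}
A \emph{form} will always mean a differential form of top degree. The
Cartier operator $\Car$ acts on the rational forms of a variety
\cite[\S1.3]{BK}. It is additive, commutes with isomorphisms,
preserves regularity on smooth open sets, and satisfies
\[
  \Car(f^p\theta)=f\,\Car(\theta).
\]
We call a form $\eta$ \emph{logarithmic} if $\Car(\eta)=\eta$.

A \emph{smooth model} of $X$ is a smooth variety with a birational
morphism to $X$, not necessarily proper. Suppose that $\nu$ is a
nowhere vanishing form on $O$. Then $\nu$ generates the canonical
sheaf of $X$, and $X$ has canonical singularities precisely when $\nu$
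is regular on every smooth model.

\section{The Steinberg module and the Cartier operator}
\label{sec:module}

For $q=p^e$, let $\St_q$ be the simple $G$-module of highest weight
$(q-1)\rho$. It is still simple for the Frobenius kernel $G_e$
\cite[II.3.18]{Jan}. For $a\in\St_q^*$ and $b\in\St_q$, put
$m_{a,b}(x)=\langle a,xb\rangle$. The resulting map
$\St_q^*\otimes\St_q\to k[G]$ is equivariant for the conjugation
action on $G$. If $v$ is a highest weight vector, and $v^*$ is the
lowest weight vector of $\St_q^*$ with $\langle v^*,v\rangle=1$, then
\begin{equation}
  \label{eq:coefficient}
  \Delta^{q-1}=m_{v^*,v}.
\end{equation}

\begin{prop}
  \label{prop:invariant}
  Let $O$ be a cover of $C$, and let $\eta$ be a logarithmic form
  which is regular on $O_\Delta$. Then $\Delta\eta$ is regular on $O$
  and is $G$-invariant.
\end{prop}

\begin{proof}
  Put $\nu=\Delta\eta$. For each $q=p^e$ we have
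  \begin{equation}
    \label{eq:fixed}
    \nu=\Car^e(\Delta^q\eta)=\Car^e(\Delta^{q-1}\nu).
  \end{equation}
  For large $q$ the form $\Delta^q\eta$ is regular on $O$. Hence $\nu$
  lies in the rational $G$-module $E=H^0(O,\omega_O)$. Let
  $V\subset E$ be the finite dimensional submodule which it generates.

  Fix $q$, and consider the map
  \[
    \theta:\St_q^*\otimes\St_q\otimes V\to E,\qquad
    a\otimes b\otimes\xi\mapsto\Car^e(m_{a,b}\,\xi).
  \]
  It is additive, commutes with $G$, and satisfies
  $\theta(cy)=c^{1/q}\theta(y)$ for $c\in k$. Its image is therefore a
  finite dimensional submodule $E_e$, and $\theta$ is a surjective
  homomorphism of $G$-modules onto the Frobenius twist $E_e^{[e]}$. By
  \eqref{eq:coefficient} and \eqref{eq:fixed} we have $\nu\in E_e$, so
  $V\subset E_e$.

  We claim that the adjoint map
  \[
    \theta':\St_q\otimes V\to\St_q\otimes E_e^{[e]}
  \]
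  is also surjective. Indeed, $G_e$ acts trivially on $E_e^{[e]}$ and
  $\St_q$ is simple for $G_e$. So the image of $\theta'$ has the form
  $\St_q\otimes E'$ for a subspace $E'$ of $E_e^{[e]}$. The image of
  $\theta$ then lies in $E'$, and the claim follows.

  Let $\lambda$ be a dominant weight of $V$. By the claim,
  $(q-1)\rho+q\lambda$ is a weight of $\St_q\otimes V$. Thus
  $q\lambda\le\mu$ for some weight $\mu$ of $V$. Since $V$ does not
  depend on $q$, and since a non-zero dominant weight has positive
  height, we conclude that $\lambda=0$. Hence $G$ acts trivially on
  $V$.
\end{proof}

\section{The Steinberg character and the big cell}
\label{sec:character}

In this section $k$ is an algebraic closure of $\F_p$. We give $G$ its
split structure over $\F_q$, with $T$ split and $B$ rational. Write
$\chi$ for the Steinberg character of $G(\F_q)$. Congruences are taken
in the ring of algebraic integers.

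\begin{lem}
  \label{lem:congruence}
  Let $f$ be a class function on $G(\F_q)$ whose values are algebraic
  integers. Then
  \[
    \sum_{x\in\Omega(\F_q)}f(x)\equiv
    q^{-N}\sum_{x\in G(\F_q)}f(x)\chi(x)\pmod q .
  \]
\end{lem}

\begin{proof}
  For $w\in W$ choose a rational representative $\dot w$, with
  $\dot 1=1$. Put $U_w=U\cap\dot wU^-\dot w^{-1}$ and
  \[
    S_w=\sum_{b\in B(\F_q)}f(\dot wb).
  \]
  An element of $BwB$ is uniquely a product $y\dot wb$ with $y\in U_w$
  and $b\in B$. It lies in $\Omega$ if and only if $y\dot w$ does, and
  it is conjugate to $\dot wby$. Hence
  \[
    \sum_{x\in\Omega(\F_q)}f(x)=\sum_{w\in W}r_wS_w,
  \]
  where $r_w$ is the number of rational points of $(BwB\cap B^-B)/B$.
  This number is the value at $q$ of the Kazhdan--Lusztig polynomial
  $R_{1,w}$ \cite{Deo}, whose constant term is $(-1)^{|w|}$. The sum
  is thus congruent modulo $q$ to $f(\sigma)$, where $f$ is extended
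  linearly to the group algebra and
  \[
    \sigma=\sum_{w\in W}\ \sum_{b\in B(\F_q)}(-1)^{|w|}\,\dot wb .
  \]

  The left ideal of the complex group algebra generated by $\sigma$ is
  the Steinberg representation, which is irreducible of dimension
  $q^N$ \cite{Ste}. So every other irreducible character vanishes on
  $\sigma$. The coefficient of $1$ in $\sigma$ is $1$, and evaluating
  the regular character gives $\chi(\sigma)=q^{-N}|G(\F_q)|$.
  Therefore
  \[
    f(\sigma)=\langle f,\chi\rangle\,\chi(\sigma)
    =q^{-N}\sum_{x\in G(\F_q)}f(x)\chi(x). \qedhere
  \]
\end{proof}

\begin{prop}
  \label{prop:count}
  Suppose that $s\in T(\F_q)$. If $f$ is as in the lemma and vanishes
  outside $\Cb$, then
  \[
    \sum_{x\in\Omega(\F_q)}f(x)\equiv f(s)\pmod q .
  \]
\end{prop}

\begin{proof}
  The character $\chi$ vanishes on elements which are not semisimple.
  Since $M$ is split, $\chi(s)$ is the $p$-part of $|M(\F_q)|$
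  \cite[Theorem 6.5.9]{Car}. By Lemma \ref{lem:closure} and Lang's
  theorem, the rational semisimple elements of $\Cb$ form a single
  $G(\F_q)$-class. So the right hand side in Lemma
  \ref{lem:congruence} equals
  \[
    f(s)\cdot|G(\F_q)|_{p'}\big/|M(\F_q)|_{p'} .
  \]
  For a split connected reductive group of rank $r$, the prime-to-$p$
  part of the order is $(q-1)^r\sum_wq^{|w|}$, the sum being over its
  Weyl group. This is congruent to $(-1)^r$ modulo $q$. The quotient
  above is therefore an integer congruent to $1$.
\end{proof}

\section{Weights and logarithmic forms}
\label{sec:weights}

We continue to suppose that $k$ is an algebraic closure of $\F_p$. We
take $q$ so large that $s$, $u$, and the finitely many other objects
under discussion are defined over $\F_q$. Cohomology is always that of
varieties over $k$, and $\Fr$ denotes the geometric Frobenius relative
to $\F_q$. Fix a prime $\ell\ne p$.

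\subsection{The intersection complex}
Let $K$ be the intersection complex of $\Cb$, normalized so that
$K|_C=\Ql$. Thus $K[d]$ is perverse.

We use the decomposition theorem in the following form
\cite[5.3.11, 5.4.4, 5.4.5]{BBD}. Let $\varphi$ be a proper morphism
with smooth source, and let $P$ be a direct summand of
$R\varphi_*\Ql$, all over $\F_q$. Then each perverse cohomology sheaf
${}^pH^j(P)$ is, over $\F_q$, a direct sum of intermediate extensions
of local systems. Over $k$, the complex $P$ is the direct sum of the
${}^pH^j(P)[-j]$.

Say that $K'$ \emph{occurs} in $P$ if it is a direct summand, over
$\F_q$, of some ${}^pH^j(P)[-j]$. For a locally closed subset $S$ of
the target, the spectral sequence
$H^a_c(S,{}^pH^b(P))\Rightarrow H_c^{a+b}(S,P)$ degenerates, and it
commutes with Frobenius. Hence:
\begin{equation}
  \label{eq:occurs}
  \parbox{0.8\textwidth}{if $K'$ occurs in $P$, each eigenvalue of
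    Frobenius on $H^i_c(S,K')$ is an eigenvalue on $H^i_c(S,P)$.}
\end{equation}
This applies in particular to stalks, and over any finite extension of
$\F_q$.

\begin{lem}
  \label{lem:stalk}
  Put $h=\dim\mathscr{H}^0(K)_s$. Then $h\ge1$, and for all $n\ge1$
  \[
    \sum_i(-1)^i\tr(\Fr^n,\mathscr{H}^i(K)_s)\equiv h\pmod{q^n}.
  \]
\end{lem}

\begin{proof}
  The complex $K$ has no cohomology in negative degrees, and
  $\mathscr{H}^0(K)$ is the direct image of the constant sheaf on $C$.
  Since $s\in\Cb$, we have $h\ge1$.

  By Lemma \ref{lem:closure}, the map $\pi$ is semismall, and its
  fibres over $C$ have dimension $e$ with $d+2e=2N$. So
  $R\pi_*\Ql[2N]$ is perverse, and its summand with support $\Cb$ is
  the intermediate extension of the local system
  $R^{2e}\pi_*\Ql|_C$; compare \cite{BM}. After a twist by $\Ql(e)$,
  this is the permutation local system on the $e$-dimensional
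  components of the fibres, which has a constant summand. Thus
  $K(-e)[-2e]$ occurs in $R\pi_*\Ql$.

  The fibre $\pi^{-1}(s)$ is the flag variety of the split group $M$.
  It has no odd cohomology, and $\Fr$ acts on its $H^{2j}$ by $q^j$.
  By \eqref{eq:occurs}, $\mathscr{H}^i(K)_s$ vanishes for odd $i$, and
  for even $i$ the only eigenvalue of $\Fr$ on it is $q^{i/2}$.
\end{proof}

\begin{prop}
  \label{prop:eigenvalue}
  Let $\varphi:\Yt\to\Cb$ be proper, surjective and generically
  finite, with $\Yt$ a smooth variety. Let $\Gamma$ be a finite group
  of automorphisms of $\Yt$ over $\Cb$. Then $1$ is an eigenvalue of
  $\Fr$ on $H^i_c(\Yt_\Delta,\Ql)^\Gamma$ for some $i\ge d$.
\end{prop}

\begin{proof}
  Put $P=(R\varphi_*\Ql)^\Gamma$. On a dense open subset of $C$, this
  is a local system having $\Ql$ as a direct summand. Hence $K$ occurs
  in $P$.

  For $x\in\Cb(\F_{q^n})$ let $f_n(x)$ be the alternating trace of
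  $\Fr^n$ on the stalk $K_x$, and extend $f_n$ by zero to
  $G(\F_{q^n})$. Since $K$ is canonically attached to $\Cb$, this is a
  class function. The eigenvalues of Frobenius on the cohomology of
  $\varphi^{-1}(x)$ are algebraic integers \cite[5.2.2]{SGA7}. By
  \eqref{eq:occurs}, so are the values of $f_n$.

  For an eigenvalue $\alpha$ of $\Fr$, let $m(\alpha)$ be the
  alternating sum of its multiplicities in the spaces
  $H^i_c(\Cb_\Delta,K)$. The trace formula, Proposition
  \ref{prop:count} and Lemma \ref{lem:stalk} give
  \[
    \sum_\alpha m(\alpha)\alpha^n=\sum_{x\in\Omega(\F_{q^n})}f_n(x)
    \equiv f_n(s)\equiv h\pmod{q^n}.
  \]
  Thus, for every $n\ge1$, the number
  \[
    a_n=(m(1)-h)\,q^{-n}+\sum_{\alpha\ne1}m(\alpha)(\alpha/q)^n
  \]
  is an algebraic integer. By inverting a Vandermonde matrix, we can
  write $(m(1)-h)q^{-n}$ as a linear combination of
  $a_n,a_{n+1},\dots,a_{n+t}$, where $t$ and the algebraic
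  coefficients do not depend on $n$. So the rational numbers
  $(m(1)-h)q^{-n}$ have bounded denominators. It follows that
  $m(1)=h>0$.

  Hence $1$ is an eigenvalue on some $H^i_c(\Cb_\Delta,K)$. As
  $\Cb_\Delta$ is affine and $K[d]$ is perverse, Artin's vanishing
  theorem \cite[4.1.2]{BBD} gives $i\ge d$. Now apply
  \eqref{eq:occurs}.
\end{proof}

\subsection{Cohomology with $p$-adic coefficients}
For a reduced quasi-projective scheme $S$ over $k$ we consider the
\'etale cohomology groups $H^i_c(S,\Z/p^n)$, their inverse limit
$H^i_c(S,\Z_p)$, and $H^i_c(S,\Q_p)=H^i_c(S,\Z_p)\otimes\Q$. The next
lemma is standard.

\begin{lem}
  \label{lem:p-adic}
  \begin{enumerate}
  \item The groups $H^i_c(S,\Z/p^n)$ are finite, and they vanish for
    $i>\dim S$.
  \item If $S$ is a variety of dimension $d$ and
    $H^d_c(S,\Q_p)\ne0$, then there is a non-zero logarithmic form
    which is regular on the smooth locus of $S$.
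  \end{enumerate}
\end{lem}

\begin{proof}
  Let $j:S\to\overline S$ be a projective compactification, and let
  $\mathscr{I}$ be the ideal sheaf of the boundary. Write $\mathsf{F}$
  for the $p$-th power map. The Artin--Schreier sequence
  \[
    0\to j_!\F_p\to\mathscr{I}\xrightarrow{\mathsf{F}-1}\mathscr{I}\to0
  \]
  is exact in the \'etale topology. The map $\mathsf{F}-1$ is
  surjective on the finite dimensional spaces
  $H^i(\overline S,\mathscr{I})$, so $H^i_c(S,\F_p)$ is the finite
  group of fixed points of $\mathsf{F}$ on
  $H^i(\overline S,\mathscr{I})$. Assertion (1) follows by induction
  on $n$. In particular, long exact sequences pass to the inverse
  limit, and the $H^i_c(S,\Z_p)$ are finitely generated
  $\Z_p$-modules.

  In the situation of (2), $H^d_c(S,\Z_p)/p$ is non-zero, and it
  embeds in $H^d_c(S,\F_p)$. So $\mathsf{F}$ is not nilpotent on
  $H^d(\overline S,\mathscr{I})$. The dual of this space is
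  $\Hom(\mathscr{I},\omega_{\overline S})$. Since the dualizing sheaf
  $\omega_{\overline S}$ is torsion free, this dual embeds in the
  space of regular forms on the smooth locus of $S$. The Cartier
  operator is the trace of the Frobenius morphism, so it acts on this
  subspace as the transpose of $\mathsf{F}$. Finally, a
  $p^{-1}$-linear operator which is not nilpotent on a finite
  dimensional $k$-space has a non-zero fixed vector.
\end{proof}

Let $S$ be smooth and projective over $\F_q$. By Deligne's theorem
\cite{Del}, the eigenvalues of $\Fr$ on $H^b(S,\Ql)$ have complex
absolute value $q^{b/2}$. The same is true for $H^b(S,\Q_p)$. Indeed,
after extension of scalars this space is the part of slope $0$ of
crystalline cohomology \cite[II.5.4]{Ill}, and the characteristic
polynomials of $\Fr$ on crystalline and $\ell$-adic cohomology agree
\cite{KM}.

\subsection{Existence of logarithmic forms}

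\begin{theorem}
  \label{thm:log}
  Let $Y$ be a variety with a projective, surjective and generically
  finite morphism to $\Cb$. Then there is a non-zero logarithmic form
  which is regular on the smooth locus of $Y_\Delta$.
\end{theorem}

\begin{proof}
  Apply de Jong's theorem \cite[Theorem 7.3]{dJ} to $Y$ and its closed
  subset $\{\Delta=0\}$. We obtain a proper, surjective and
  generically finite morphism $\Yt\to Y$, a finite group $\Gamma$ of
  automorphisms of $\Yt$ over $Y$, and a $\Gamma$-equivariant open
  immersion of $\Yt$ in a smooth projective variety $\widehat Y$, such
  that:
  \begin{itemize}
  \item the extension $k(Y)\subset k(\Yt)^\Gamma$ is purely
    inseparable;
  \item $D=\widehat Y\smallsetminus\Yt_\Delta$ is a divisor with
    strict normal crossings.
  \end{itemize}
  For a set $I$ of components of $D$, let $D_I$ be their intersection,
  with $D_\varnothing=\widehat Y$. Each $D_I$ is smooth and
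  projective, and it is empty if $|I|>d$. We suppose that all
  components of all the $D_I$ are defined over $\F_q$.

  Let $R$ be either $\Ql$ or $\Q_p$. The extension by zero of the
  constant sheaf on $\Yt_\Delta$ is resolved by the constant sheaves
  on the $D_I$. This gives a spectral sequence
  \[
    E_1^{a,b}=\bigoplus_{|I|=a}H^b(D_I,R)\otimes\det(\Z^I)
    \ \Longrightarrow\ H^{a+b}_c(\Yt_\Delta,R),
  \]
  compatible with $\Gamma$ and $\Fr$. The row $b=0$ is
  $\Lambda^\bullet\otimes R$, where
  \[
    \Lambda^a=\bigoplus_{|I|=a}\Z^{\pi_0(D_I)}\otimes\det(\Z^I)
  \]
  defines a complex of $\Z\Gamma$-modules \emph{which does not depend
  on $R$}. Frobenius acts trivially on this row, and $1$ is not an
  eigenvalue on any other row. So for both choices of $R$, the
  generalized $1$-eigenspace of $\Fr$ on
  $H^i_c(\Yt_\Delta,R)^\Gamma$ is
  \[
    \bigl(H^i(\Lambda^\bullet)\otimes\Q\bigr)^\Gamma\otimes_\Q R .
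  \]
  This vanishes for $i>d$. By Proposition \ref{prop:eigenvalue} with
  $R=\Ql$, it is non-zero for $i=d$. Taking $R=\Q_p$, we conclude that
  \[
    H^d_c(\Yt_\Delta,\Q_p)^\Gamma\ne0 .
  \]

  Choose a dense open set $Y_0\subset Y_\Delta$, with inverse image
  $\Yt_0$, such that $\Gamma$ acts freely on $\Yt_0$ and
  $\Yt_0/\Gamma\to Y_0$ is finite, surjective and radicial. Then
  $H^d_c(Y_0,\Q_p)=H^d_c(\Yt_0,\Q_p)^\Gamma$. The complement of
  $\Yt_0$ in $\Yt_\Delta$ has dimension less than $d$. So by Lemma
  \ref{lem:p-adic}(1), the map
  \[
    H^d_c(Y_0,\Q_p)\to H^d_c(\Yt_\Delta,\Q_p)^\Gamma
  \]
  is surjective. It factors through $H^d_c(Y_\Delta,\Q_p)$, because
  $\Yt_\Delta\to Y_\Delta$ is proper. Thus
  $H^d_c(Y_\Delta,\Q_p)\ne0$, and Lemma \ref{lem:p-adic}(2) completes
  the proof.
\end{proof}

\section{The singularities of a conjugacy class}
\label{sec:main}

Now $k$ is again any algebraically closed field of characteristic $p$.

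\subsection{Simply connected groups}
A $G$-module has a \emph{good filtration} if it has an exhaustive
ascending filtration whose quotients are dual Weyl modules
$\nabla(\lambda)$. We recall Mathieu's criterion \cite{Mat}, in the
form of \cite[Lemma 4.1.6 and Theorem 4.2.13]{BK}. For a $G$-variety
$S$, let $\End_F(S)$ be the space of $p^{-1}$-linear endomorphisms of
$\OO_S$, with scalars acting by precomposition. A Frobenius splitting
is \emph{$B$-canonical} if it is the image of a lowest weight vector
under a $B$-module map
\[
  \St_p\otimes k_{(p-1)\rho}\to\End_F(S).
\]
If such a splitting exists, then $H^0(S,\mathscr{L})$ has a good
filtration for each $G$-linearized line bundle $\mathscr{L}$.

\begin{theorem}
  \label{thm:main}
  Let $G$ be semisimple and simply connected, in any characteristic
  $p>0$. Let $O$ be a cover of a conjugacy class $C$, for example $C$
  itself, and put $X=\Spec k[O]$.
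  \begin{enumerate}
  \item There is a nowhere vanishing $G$-invariant form $\nu$ on $O$.
  \item The form $\nu$ is regular on every smooth model of $X$. Thus
    $X$ has trivial canonical class and canonical singularities.
  \item The varieties $O$ and $X$ have $B$-canonical Frobenius
    splittings.
  \item For each $G$-linearized line bundle $\mathscr{L}$ on $O$, the
    module $H^0(O,\mathscr{L})$ has a good filtration. In particular,
    $k[O]$ has a good filtration.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We suppose first that $k$ is an algebraic closure of $\F_p$.

  (1) Theorem \ref{thm:log}, applied to $Y=X$, gives a non-zero
  logarithmic form $\eta$ which is regular on $O_\Delta$. By
  Proposition \ref{prop:invariant}, $\nu=\Delta\eta$ is invariant.
  Since $O$ is homogeneous, $\nu$ vanishes nowhere, and every
  invariant form is a scalar multiple of it.

  (2) Let $Y'\to X$ be a smooth model and let $y\in Y'$. We must show
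  that $\nu$ is regular at $y$. Composing $Y'\to X$ with the action of
  an element of $G$ does not change the pull-back of $\nu$. So we may
  suppose that $\Delta(y)\ne0$. We may also suppose that $Y'$ is
  affine. Then $Y'$ is a dense open subset of a variety $Y$ which is
  projective over $X$.

  Theorem \ref{thm:log} gives a non-zero logarithmic form $\eta'$
  which is regular on the smooth locus of $Y_\Delta$, and in
  particular at $y$. The proper birational map $Y\to X$ is an
  isomorphism over an open subset of the smooth variety $O$ whose
  complement has codimension at least $2$. Hence $\eta'$ is regular on
  $O_\Delta$. By Proposition \ref{prop:invariant}, $\Delta\eta'$ is a
  non-zero scalar multiple of $\nu$. So $\nu$ is regular at $y$.

  (3) For $a\in\St_p^*$ and $b\in\St_p$, define
  $\tau_{a,b}\in\End_F(O)$ by
  \[
    \tau_{a,b}(f)\,\nu=\Car(m_{a,b}\,f\,\nu).
  \]
  Since $\nu$ is invariant, $a\otimes b\mapsto\tau_{a,b}$ is a
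  homomorphism of $G$-modules. By \eqref{eq:coefficient} and
  \eqref{eq:fixed} we have $\tau_{v^*,v}(1)=1$, so $\tau_{v^*,v}$ is a
  splitting. Restricting the homomorphism to the $B$-submodule
  $\St_p^*\otimes kv\simeq\St_p\otimes k_{(p-1)\rho}$ shows that this
  splitting is $B$-canonical. Taking global sections, we get the same
  for $X$. Assertion (4) now follows from Mathieu's criterion.

  Now let $k$ be arbitrary, and let $k_0\subset k$ be the algebraic
  closure of $\F_p$. The elements of $T$ on which exactly the same
  roots are trivial as on $s$ form a non-empty locally closed subset
  defined over $k_0$. Let $s_0$ be a $k_0$-point of it; the
  centralizer of $s_0$ is $M$. The group $M$ has finitely many
  unipotent classes over $k_0$, and these still cover its unipotent
  variety over $k$. So we may suppose that $u\in M(k_0)$.

  The Jordan components of an element lie in the closed subgroup which
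  it generates, and centralizers of semisimple elements are smooth.
  Hence $su$ and $s_0u$ have the same scheme-theoretic centralizer,
  namely that of $u$ in $M$. As a $G$-variety, $O$ therefore arises by
  extension of scalars from a cover $O_0$ of a class over $k_0$.
  Assertions (1) and (3) follow by extension of scalars, and (4)
  follows from (3).

  Finally, suppose that $\nu$ has a pole on a smooth model $Y$ over
  $k$. After shrinking $Y$, we have $\nu=t^{-m}\theta$, where $m>0$,
  the function $t$ is a non-zero non-unit, and $\theta$ is a nowhere
  vanishing form. Spread out $Y\to X$, $t$ and $\theta$ over a
  finitely generated $k_0$-subalgebra of $k$. A general closed fibre
  is then a smooth model of $\Spec k_0[O_0]$ on which $\nu$ has a
  pole. This contradiction proves (2).
\end{proof}

\subsection{Reductive groups and ground fields}
\label{sub:reductive}

In this subsection $G$ is any connected reductive group.

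\begin{cor}
  \label{cor:reductive}
  Let $C$ be a conjugacy class of $G$. The normalization of $\Cb$ is
  $\Spec k[C]$, it is Frobenius split, and $k[C]$ has a good
  filtration. If the derived group of $G$ is simply connected,
  assertions (1) and (2) of Theorem \ref{thm:main} hold for $C$.
\end{cor}

\begin{proof}
  Let $G'\to G$ be the simply connected cover of the derived group.
  Its kernel $\mu$ is a finite, central, diagonalizable group scheme.
  After multiplying by a central element, we may suppose that $C$ is
  the image of the class $C'$ of some $g'\in G'$. Then $\Cb$ is the
  image of $\overline{C'}$ under a finite map. So $\Cb\smallsetminus C$
  has codimension at least $2$, and $\Spec k[C]$ is the normalization.

  We have $C=G'/Z_1$, where $Z_1$ is the group scheme of all $x$ whose
  commutator with $g'$ lies in $\mu$. This commutator is a
  homomorphism $Z_1\to\mu$, and its kernel is the centralizer of $g'$.
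  So $C'\to C$ is a $G'$-equivariant torsor under a diagonalizable
  group scheme. It follows that $k[C]$ is a direct summand of $k[C']$,
  both as a $k[C]$-module and as a $G'$-module. Frobenius splittings
  and good filtrations pass to such summands. Moreover, the centre of
  $G$ acts trivially, so a good filtration for $G'$ is one for $G$.
  If $\mu$ is trivial, then $C=C'$.
\end{proof}

The centralizer of an element is usually far from reductive.
Nevertheless, its invariants behave well on modules with a good
filtration.

\begin{cor}
  Let $Z$ be the scheme-theoretic centralizer of any $g\in G$. Let
  $0\to V'\to V\to V''\to0$ be an exact sequence of $G$-modules in
  which $V'$ has a good filtration. Then $V^Z\to(V'')^Z$ is
  surjective.
\end{cor}

\begin{proof}
  We have $V^Z=(V\otimes k[C])^G$, and likewise for $V''$. The module
  $V'\otimes k[C]$ has a good filtration, by Corollary
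  \ref{cor:reductive} and the tensor product theorem \cite{Mat}.
  Hence $H^1(G,V'\otimes k[C])=0$.
\end{proof}

\begin{cor}
  \label{cor:ground}
  Suppose that $G$ is defined over a subfield $F$ of $k$, and that its
  derived group is simply connected. Let $Z$ be the scheme-theoretic
  centralizer of $g\in G(F)$. Then $G/Z$ has a nowhere vanishing
  invariant form defined over $F$. This form is regular on every
  smooth $F$-variety with a birational morphism to $\Spec F[G/Z]$.
\end{cor}

\begin{proof}
  The $F$-scheme $G/Z$ becomes the class of $g$ over $k$. Global
  sections and invariants commute with extension of the ground field,
  and regularity of a form may be checked over $k$.
\end{proof}

\begin{rem}
  If $F$ is a local field, the absolute value of this form is the
  measure which defines the orbital integral. The corollary says that
  its density is locally bounded on every smooth model. Suppose that
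  $p$ is good and $g$ is unipotent, and use a Springer isomorphism to
  pass to the Lie algebra. On the model
  $G\times^P\mathfrak{g}_{\ge2}$, the density is then Ranga Rao's
  function, constructed in \cite[\S8.1]{McN}.
\end{rem}

\section{An example: a symplectic group in characteristic 2}
\label{sec:example}

In this section $G$ is again semisimple and simply connected. We show
that covers of degree divisible by $p$ obstruct the natural
strengthenings of Theorem \ref{thm:main}. The first argument below is
a case of one in \cite{CST}. The second is modelled on Fogarty's
computation \cite{Fog} of the depth of a wild cyclic quotient.

\begin{prop}
  \label{prop:wild}
  Let $O'\to O$ be a map of covers of $C$ which is Galois with group
  $A$, and put $X=\Spec k[O]$.
  \begin{enumerate}
  \item If $p$ divides $|A|$, then $X$ is not strongly $F$-regular.
  \item Suppose that $A=\Z/p$, and that $O'$ extends to an $A$-torsor
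    over an open set $X_0\supset O$ whose complement in $X$ has
    codimension at least $3$. Then $X$ does not satisfy Serre's
    condition $S_3$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $x'$ be the unique point of $X'=\Spec k[O']$ above $s$ (Lemma
  \ref{lem:one-point}).

  (1) A strongly $F$-regular ring is a direct summand of each
  module-finite extension domain \cite[Theorem 5.25]{HH}. Since
  $O'\to O$ is \'etale, each $k[O]$-linear map $k[O']\to k[O]$ has the
  form $f\mapsto\tr(af)$ with $a\in k[O']$. For a retraction we would
  need $\tr(a)=1$. But $A$ fixes $x'$, so the value of $\tr(a)$ at
  $x'$ is $|A|\,a(x')=0$.

  (2) Suppose that $X$ satisfies $S_3$. Then $k[X_0]=k[X]$ and
  $H^1(X_0,\OO)=H^1(X,\OO)=0$. By the Artin--Schreier sequence, the
  torsor is given by an equation $y^p-y=f$ with $f\in k[X]$. This
  equation defines a finite \'etale cover of $X$ of degree $p$. That
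  cover is normal and restricts to $O'$ over $O$, so it is $X'$.
  Hence $X'$ has $p$ points above $s$, which is a contradiction.
\end{proof}

If $p$ is bad for $G$, the centralizer of a regular unipotent element
has a component group of order divisible by $p$ \cite[III.1.14]{SS}.
So strong $F$-regularity fails for some class at every bad prime.

Now let $p=2$. Fix $a\ge1$ and put $n=2a+3$. Let $L$ be a vector space
of dimension $n$, and give $V=L\oplus L^*$ its standard alternating
form $\beta$. Let $J\in\GL(L)$ be unipotent, with one Jordan block of
size $3$ and $a$ blocks of size $2$. Let $u\in G=\SP(V)$ act by $J$ on
$L$ and by the contragredient of $J$ on $L^*$.

\begin{theorem}
  \label{thm:example}
  Let $C$ be the class of $u$ in $\SP_{4a+6}$. The normalization $X$
  of $\Cb$ is Frobenius split, with trivial canonical class and
  canonical singularities, but it does not satisfy $S_3$. In
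  particular, it is not Cohen--Macaulay.
\end{theorem}

\begin{proof}
  The first assertions are contained in Theorem \ref{thm:main}. For
  the last, we verify the hypotheses of Proposition
  \ref{prop:wild}(2).

  For $x\in\Cb$ put $\xi=x-1$, and consider the quadratic form
  $Q_x(v)=\beta(v,\xi v)$ on $V$. Since $x$ preserves $\beta$, the
  polar form of $Q_x$ is
  \[
    (v,w)\mapsto\beta(\xi v,\xi w)=\beta(v,x^{-1}\xi^2w).
  \]
  This form is alternating, with radical $\ker\xi^2$. So $\xi^2$ has
  even rank. The rank is $2$ on $C$, and it is therefore $0$ or $2$ on
  $\Cb$. Let $C_0\subset\Cb$ be the open set where it is $2$. For
  $x=u$ and $(l,\lambda)\in L\oplus L^*$, we find that
  \[
    Q_u(l,\lambda)=\lambda\bigl((J+J^{-1})l\bigr)
    =\lambda\bigl(J^{-1}(J-1)^2l\bigr).
  \]
  So $Q_u$ vanishes on $\ker(u-1)^2$. The spaces $\ker\xi^2$ form a
  vector bundle on $C_0$, and by density $Q_x$ vanishes on $\ker\xi^2$
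  for all $x\in C_0$. Thus $Q_x$ induces a quadratic form with
  non-degenerate polar form on the plane $V/\ker\xi^2$. Its two
  isotropic lines define a $G$-equivariant \'etale double cover of
  $C_0$.

  This cover is connected over $C$. Indeed, for $x=u$ the two lines
  are the images of $L$ and $L^*$. Since $J$ is conjugate to its
  contragredient, it preserves a non-degenerate bilinear form on $L$.
  The corresponding isomorphism $L\to L^*$ and the inverse of its
  transpose together define an element of $G$ which centralizes $u$
  and exchanges $L$ with $L^*$. We thus obtain a cover $O'\to C$ with
  group $\Z/2$, and it extends to a torsor over the inverse image
  $X_0$ of $C_0$ in $X$.

  It remains to bound the dimension of $\Cb\smallsetminus C_0$. Let
  $x\in G$ be unipotent with Jordan type $\lambda$. Write $\lambda'$
  for the transposed partition, and $m_i$ for the number of parts
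  equal to $i$. By \cite{Hes} or \cite[\S I.2]{Spa}, the centralizer
  of $x$ has dimension
  \[
    \frac12\Bigl(\sum_i(\lambda'_i)^2+\sum_{i\text{ odd}}m_i\Bigr)
    +\sum_{i\in I}m_i,
  \]
  where $I$ is the set of even $i$ such that
  $\beta(v,(x-1)^{i-1}v)=0$ for all $v\in\ker(x-1)^i$.

  For $u$ we have $\lambda=(3,3,2^{2a})$ and $2\in I$. Its centralizer
  has dimension $4a^2+10a+7$, so
  \[
    \dim C=4a^2+16a+14.
  \]
  If $(x-1)^2=0$ and $x-1$ has rank $m$, the formula shows that the
  class of $x$ has dimension at most
  \[
    m(2n-m+1)\le n(n+1)=4a^2+14a+12.
  \]
  Hence $X\smallsetminus X_0$ has codimension at least $2a+2\ge4$, and
  the proof is complete.
\end{proof}

\begin{rem}
  For $a=1$ this is a class of dimension $34$ in $\SP_{10}$. We do not
  know a criterion which decides, at a bad prime, for which classes
  $X$ is Cohen--Macaulay.
\end{rem}

\end{document}
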